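\documentclass[11pt]{article}
\usepackage{fullpage,parskip,amsmath,amssymb,amsthm,enumitem}
\setlist{noitemsep,leftmargin=*}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\inte}{\mathrm{int}}

\title{Finding Odd Holes and Recognizing Perfect Graphs\\ Faster in Sparse Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An \emph{odd hole} is an induced cycle of odd length at least five. By the Strong Perfect Graph Theorem, a graph is perfect exactly when neither it nor its complement has an odd hole. For a connected graph with $n$ vertices and $m$ edges, Chiu, Lai, and Lu find an odd hole in $O(mn^5)$ time and test perfection in $O(n^7)$ time. We give two faster deterministic algorithms for both problems.
\begin{enumerate}
\item The first runs in $O(m^3\log^2 n)$ time. It improves both bounds at every density. For $m=O(n)$, the exponents $6$ and $7$ both drop to $3$.
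\item The second runs in $O(4^dd^4n^2\log^2 n)$ time on graphs of degeneracy $d$. Hence both problems take near-quadratic time on graphs of bounded degree, on every proper minor-closed class, and on every other class of bounded degeneracy.
\end{enumerate}
\end{abstract}

\section{Introduction}

Let $G$ be a simple graph with $n$ vertices and $m$ edges, and let $\overline G$ be its complement. A \emph{hole} is an induced cycle of length at least four. An \emph{antihole} of $G$ is a hole of $\overline G$. Both are called \emph{odd} if their length is odd. An odd hole or odd antihole lies within one component of $G$, so we assume throughout that $G$ is connected.

The graph $G$ is \emph{perfect} if chromatic number and clique number agree on all of its induced subgraphs. Chudnovsky, Robertson, Seymour, and Thomas~\cite{CRST} proved that this holds if and only if $G$ has no odd hole and no odd antihole. Chudnovsky, Cornu\'ejols, Liu, Seymour, and Vu\v{s}kovi\'c~\cite{CCLSV} tested this condition in $O(n^9)$ time. A polynomial-time test for odd holes alone came fifteen years later, with the $O(n^9)$-time algorithm of Chudnovsky, Scott, Seymour, and Spirkl~\cite{CSSS}. Lai, Lu, and Thorup~\cite{LLT} lowered the time to $O(m^2n^4)$. Chiu, Lai, and Lu~\cite[Theorem~1]{CLL} lowered it to $O(mn^5)$, which gives $O(n^7)$ for perfection. These are the best published bounds that we know.

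These bounds gain little from sparsity. With $m=O(n)$, the odd-hole bound is still $O(n^6)$. The perfection bound does not change at all, because $\overline G$ is then dense. Our first result charges the search in both $G$ and $\overline G$ to the edges of $G$.

\begin{theorem}\label{thm:main}
For a connected graph $G$ with $n$ vertices and $m$ edges, each of the following can be done in $O(m^3\log^2n)$ time:
\begin{enumerate}[label=(\arabic*)]
\item find an odd hole of $G$ or report that there is none;
\item find an odd antihole of $G$ or report that there is none;
\item decide whether $G$ is perfect.
\end{enumerate}
\end{theorem}

This saves a factor of at least $n/\log^2 n$ over~\cite{CLL} for every $m$. For $m=O(n)$ the saving is $n^3/\log^2n$ for odd holes and $n^4/\log^2n$ for perfection.

The \emph{degeneracy} of $G$ is the least $d$ such that every nonempty subgraph of $G$ has a vertex of degree at most $d$. Our second result saves another factor of $n$ when $d$ is bounded.

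\begin{theorem}\label{thm:deg}
If $G$ has degeneracy $d\ge1$, then each task of Theorem~\ref{thm:main} can be done in $O(4^dd^4n^2\log^2n)$ time.
\end{theorem}

\subsection{Technical overview and related work}

{\bf Cleaning with two edges\quad} We follow the plan of~\cite{CCLSV,CSSS}. First we exclude pyramids, jewels, and $5$-holes, each of which contains an odd hole. Then we \emph{clean} a shortest odd hole $C$ by deleting its major vertices, a technique that goes back to Conforti and Rao~\cite{CR}. Finally we recover an odd hole from shortest paths. The cleaning in~\cite{CSSS,LLT,CLL} guesses a major vertex $x$, an edge of $C$ that dominates the major non-neighbors of $x$, and further vertices of $C$. We guess only an induced path $uxx'v$ with three edges. There are $O(m^2)$ such paths in $G$, and equally many in $\overline G$. Three points make this suffice.
\begin{itemize}
\item Unless an edge of $C$ dominates all major vertices, $C$ has a subpath from $u$ to $v$, called a \emph{sweep}, that dominates them. Two adjacent major vertices $x$ and $x'$ see only its ends, and they also dominate all major vertices (Lemma~\ref{lem:sweep}). So the sweep survives the deletion of the neighbors of $x$ and $x'$, and no major vertex does.
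\item The sweep can be chosen shorter than half of $C$. It is then a shortest path, and no midpoint has to be guessed. As in~\cite{CSSS}, we clean with the union of all shortest paths between its ends.
\item The next vertex of $C$ beyond $u$ must be told apart from the major vertices that see only $u$. Any of those vertices can serve as $x$. If $x$ is the one whose index is closest to that of the next vertex, then one of $O(\log n)$ intervals of indices separates the next vertex from all of them. The same is done at $v$, so a factor $\log^2 n$ replaces two guessed vertices.
\end{itemize}

{\bf Bounded degeneracy\quad} Here we take the first major vertex $y$ in a degeneracy order. Its major neighbors are among its $d$ later neighbors. We show that its major non-neighbors are controlled by a triangle through $y$ and at most one more vertex (Lemma~\ref{lem:nonnbr}). We also need a new pyramid test. The test of~\cite{LLT} turns neighborhoods into cliques before calling the three-in-a-tree algorithm, which destroys sparsity. Ours adds no edges (Lemma~\ref{lem:easydeg}).

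{\bf Related work\quad} The three-in-a-tree problem and its use for pyramids are due to Chudnovsky and Seymour~\cite{CS}. The pyramid test of~\cite[Theorem~1.3]{LLT} alone is bounded there by $O(mn^3\log^2n)$, which exceeds Theorem~\ref{thm:main} when $m=o(n^{3/2})$. Hsu~\cite{Hsu} recognizes planar perfect graphs in $O(n^3)$ time. Agrawal and Komarath~\cite[Theorem~4]{AK} detect an induced $7$-cycle in $\tilde O(nm^2)$ time, where $\tilde O$ hides polylogarithmic factors. For $m=O(n)$, Theorem~\ref{thm:main} attains that bound for odd holes of unrestricted length.

\subsection{Preliminaries and roadmap}

We write $N(v)$ and $N[v]$ for the open and closed neighborhoods of $v$, and $N[U]$ for the union of $N[v]$ over $v\in U$. The length of a path or cycle $P$ is $\|P\|$, and $\inte(P)$ is the set of interior vertices of a path $P$. We build the adjacency matrix of $G$ once, in $O(n^2)$ time. Note that $n\le m+1$.

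A \emph{pyramid} with \emph{base} $B=\{b_1,b_2,b_3\}$ and \emph{apex} $a$ is an induced subgraph consisting of the triangle $B$ and three paths, its \emph{legs}, from $a$ to $b_1,b_2,b_3$. The legs meet only in $a$, each has positive length, and at most one has length one. Two legs of equal parity give an odd hole.

A \emph{jewel} consists of a cycle $v_1v_2v_3v_4v_5$ in which $v_1v_3$, $v_2v_4$, and $v_1v_4$ are non-edges, together with an induced $v_1v_4$-path $P$ whose interior avoids $N[\{v_2,v_3,v_5\}]$. Closing $P$ through $v_5$, or through $v_2$ and $v_3$, gives an odd hole. We call a graph \emph{plain} if it has no pyramid, no jewel, and no $5$-hole.

Let $C$ be a shortest odd hole of a graph. A vertex is \emph{major} for $C$ if its neighbors on $C$ do not lie within three consecutive vertices of $C$. Let $M$ be the set of major vertices. The hole $C$ is \emph{clean} if $M=\varnothing$. An edge of $C$ is \emph{heavy} if each major vertex is adjacent to one of its ends.

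For a nonempty $S\subseteq M$, let $\Gamma(S)$ be the set of vertices of $C$ adjacent to all of $S$. An \emph{$S$-gap} is a path of $C$ of length at least two that meets $\Gamma(S)$ exactly in its ends. A \emph{gap of $z$} is a $\{z\}$-gap, and a \emph{gap} is a gap of some $z\in M$. Every gap has length at most $\|C\|-3$.

We use four known results.

\begin{lemma}[{\cite[Theorem~1.1]{LLT}}]\label{lem:tree}
In a connected graph with $n'$ vertices and $m'$ edges, one can decide in $O(m'\log^2n')$ time whether three given vertices lie in an induced tree.
\end{lemma}

A minimal such tree is obtained with $n'$ more calls, by trying to delete each vertex in turn. We do this at most once per run, so it stays within our time bounds.

\begin{lemma}[{\cite[Theorem~4.1]{CCLSV}; see also \cite[Lemma~2.6]{CLL}}]\label{lem:geo}
Let $C$ be a clean shortest odd hole of a plain graph, and let $u,v$ be distinct nonadjacent vertices of $C$. Then the shorter $uv$-path of $C$ is a shortest $uv$-path of the graph. Replacing it by any shortest $uv$-path gives a clean shortest odd hole.
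\end{lemma}

\begin{lemma}[{\cite[Theorem~7.6]{CCLSV}; see also \cite[3.1]{CSSS}}]\label{lem:stable}
Let $C$ be a shortest odd hole of a plain graph, and let $S\subseteq M$ be a nonempty stable set. Then every $S$-gap has even length, and some edge of $C$ has both ends in $\Gamma(S)$.
\end{lemma}

\begin{lemma}[{\cite[3.3]{CSSS}}]\label{lem:even}
Let $C$ be a shortest odd hole of a plain graph in which no shortest odd hole has a heavy edge. Then every induced path between two nonadjacent major vertices with interior in $V(C)$ has even length.
\end{lemma}

Section~\ref{sec:main} proves Theorem~\ref{thm:main}, and Section~\ref{sec:deg} proves Theorem~\ref{thm:deg}. Section~\ref{sec:end} lists what remains open.

\section{Finding odd holes and odd antiholes via sweeps}\label{sec:main}

Let $G^*$ be $G$ or $\overline G$. In this section, adjacency refers to $G^*$ unless $G$ is named, while $m$ and $\deg$ always refer to $G$.

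Breadth-first search in an induced subgraph of $G^*$ takes $O(m)$ time. For $G^*=\overline G$, keep a list of the unvisited vertices and scan it from each dequeued vertex $v$. Each step of the scan either visits a new vertex or is charged to an edge of $G$ at $v$. Similarly, $N[U]$ is computable in $O(m)$ time by counting each vertex's $G$-neighbors in $U$.

\begin{lemma}\label{lem:easy}
In $O(m^3\log^2n)$ time, one can find an odd hole of $G^*$ or confirm that $G^*$ is plain.
\end{lemma}

We adapt two terms of Chang and Lu~\cite{CL}. A \emph{tracker} is a pair $(H,e)$, where $H$ is an induced subgraph of $G^*$ and $e$ is an edge of $H$. It is \emph{lucky} if $e$ lies on a clean shortest odd hole of $H$.

\begin{lemma}\label{lem:test}
There is an $O(m)$-time procedure that, given a tracker, either returns an odd hole of $G^*$ or fails. It does not fail if $G^*$ is plain and the tracker is lucky.
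\end{lemma}

Let $C$ be a shortest odd hole. For a $uv$-path $D$ of $C$, put
\[
U=\{x\in M: N(x)\cap V(D)=\{u\}\},\qquad U'=\{x\in M: N(x)\cap V(D)=\{v\}\}.
\]
We call $D$ a \emph{sweep} if $\|D\|$ is odd, $3\le\|D\|<\|C\|/2$, every major vertex has a neighbor in $D$, and both $U$ and $U'$ are nonempty.

\begin{lemma}\label{lem:sweep}
Let $C$ be a shortest odd hole of a plain graph in which no shortest odd hole has a heavy edge. Then
\begin{enumerate}[label=(\arabic*)]
\item $C$ has a sweep, and
\item for every sweep and all $x\in U$ and $x'\in U'$, the vertices $x$ and $x'$ are adjacent and $M\subseteq N[\{x,x'\}]$.
\end{enumerate}
\end{lemma}

We first derive Theorem~\ref{thm:main} from these three lemmas, and then prove them in \S\ref{sub:easy}, \S\ref{sub:test}, and \S\ref{sub:sweep}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By~\cite{CRST}, it suffices to find an odd hole of $G^*$ if there is one. By Lemma~\ref{lem:easy}, we may assume that $G^*$ is plain.

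Identify the vertices with the integers $1,\dots,n$. An \emph{interval at $x$} is the set of integers strictly between $x$ and $x+\delta$, where $|\delta|\le 2n$ is a power of two and $\delta$ has either sign. There are $O(\log n)$ intervals at $x$.

The complement of an induced path with three edges is again such a path. So each induced path $uxx'v$ of $G^*$ has its vertex set covered by two edges of $G$, and all of them can be listed in $O(m^2)$ time. For each one, apply Lemma~\ref{lem:test} to the following trackers.
\begin{enumerate}[label=(\alph*)]
\item The tracker $\bigl(G^*-(N[\{x,x'\}]\setminus\{u,x,x',v\}),\ xx'\bigr)$.
\item Let $H_0=G^*-(N[\{x,x'\}]\setminus\{u,v\})$, and skip this step if $H_0$ has no $uv$-path. Let $P$ be a shortest $uv$-path of $H_0$, and let $e$ be an edge of $P$. Let $F$ be the union of the interiors of all shortest $uv$-paths of $H_0$. For each interval $I$ at $x$ and each interval $I'$ at $x'$, take the tracker $(H,e)$ with
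\[
H=G^*-\Bigl(\bigl(N[F]\cup(N(u)\setminus I)\cup(N(v)\setminus I')\bigr)\setminus V(P)\Bigr).
\]
\end{enumerate}
Two breadth-first searches give $P$ and $F$. So the total time is $O(m^3\log^2n)$. It remains to show that some tracker is lucky if $G^*$ has an odd hole.

If a shortest odd hole has a heavy edge $xx'$, extend that edge to a path $uxx'v$ of the hole. Then tracker (a) is lucky.

Otherwise, let $C$ be a shortest odd hole, and let $D$ be a sweep with ends $u$ and $v$, given by Lemma~\ref{lem:sweep}(1). Let $A$ be the other $uv$-path of $C$, so $\|A\|\ge4$. Let $u^+$ and $v^+$ be the neighbors of $u$ and $v$ in $A$.

Choose $x\in U$ minimizing $r=|x-u^+|$. Choose $\delta$ with the sign of $u^+-x$ such that $|\delta|$ is a power of two and $r<|\delta|\le2r$. The resulting interval $I$ at $x$ contains $u^+$. Every member of $I$ differs from $u^+$ by less than $r$, so $I\cap U=\varnothing$. In the same way, choose $x'\in U'$ and an interval $I'$ at $x'$ with $v^+\in I'$ and $I'\cap U'=\varnothing$. By Lemma~\ref{lem:sweep}(2), $uxx'v$ is an induced path and $D\subseteq H_0\subseteq G^*-M$.

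The hole $C$ is clean in $G^*-M$, and $\|D\|<\|C\|/2$. By Lemma~\ref{lem:geo}, $D$ is a shortest $uv$-path of $G^*-M$, and hence of $H_0$. By the same lemma, every shortest $uv$-path of $H_0$ forms with $A$ a clean shortest odd hole of $G^*-M$. Therefore $\inte(D)\subseteq F$ and $\inte(A)\cap N[F]=\varnothing$. Together with $u^+\in I$ and $v^+\in I'$, this gives $P\cup A\subseteq H$.

Now let $z\in M$. It has a neighbor in $D$, and it is not on $P$. If it has a neighbor in $\inte(D)$, then $z\in N[F]$. If not, then $z\in U\cup U'$, since otherwise $D$ would be an odd gap of $z$. So $z\in(N(u)\setminus I)\cup(N(v)\setminus I')$. Thus $H\subseteq G^*-M$, and $P\cup A$ is a clean shortest odd hole of $H$ through $e$.
\end{proof}

\subsection{Proving Lemma~\ref{lem:easy}}\label{sub:easy}

\begin{proof}[Proof of Lemma~\ref{lem:easy}]
\emph{$5$-holes.} For each of the $O(m^2)$ induced paths with three edges, try every fifth vertex.

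\emph{Pyramids.} We use the reduction of~\cite{LLT} and count its cost by degrees. For each triangle $B=\{b_1,b_2,b_3\}$ of $G^*$, delete the edges of $B$ and all other vertices with at least two neighbors in $B$. Then make the remaining neighbors of each $b_i$ into a clique.

An induced tree through $B$ in this graph contains exactly one neighbor of each $b_i$, so it uses no added edge. Hence a minimal such tree consists of the legs of a pyramid with base $B$. Conversely, the legs of any pyramid with base $B$ form such a tree. We apply Lemma~\ref{lem:tree} to each of these graphs.

If $G^*=G$, the graph for $B$ has $O(m+\sum_i\deg(b_i)^2)$ edges. Every vertex lies in at most $m$ triangles, so the total size is $O(m^3)$.

If $G^*=\overline G$, let $\deg(b_1)\le\deg(b_2)\le\deg(b_3)$. Each remaining vertex outside $B$ is adjacent in $G$ to at least two vertices of $B$, so to $b_1$ or $b_2$. Hence the graph has $O(\deg(b_2))$ vertices and can be built in $O(\deg(b_2)\deg(b_3))$ time. The sum over all triples is $O(nm^2)=O(m^3)$.

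\emph{Jewels.} Given $(v_1,v_2,v_3,v_5)$, we search from $v_1$ through the vertices outside $N[\{v_2,v_3,v_5\}]$. We then look for a suitable $v_4$ with a neighbor among the vertices reached. This \emph{jewel test} takes $O(m)$ time. If $G^*=G$, then $v_1v_5$ and $v_2v_3$ are edges of $G$, so $O(m^2)$ tests suffice.

If $G^*=\overline G$, enumerate the triples $(v_2,v_3,v_5)$ instead. The interior of the path of a jewel lies in the set $Z$ of their common neighbors in $G$. Compute the components of $\overline G[Z]$ in $O(|Z|^2)$ time. The vertex $v_1$ is a $G$-neighbor of $v_3$, and $v_4$ is a $G$-neighbor of $v_2$. For each such pair, check in $O(1+|Z|)$ time that the five vertices have the required adjacencies and that $v_1$ and $v_4$ have $\overline G$-neighbors in a common component. A triple costs $O(\deg(v_2)\deg(v_3)\deg(v_5))$, and the sum is $O(m^3)$.
\end{proof}

\subsection{Proving Lemma~\ref{lem:test}}\label{sub:test}

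The test is related to those in~\cite[Lemma~6.8(2)]{LLT} and~\cite[Lemma~2.3]{CLL}.

\begin{proof}[Proof of Lemma~\ref{lem:test}]
Let the tracker be $(H,b_1b_2)$, and let $\rho_i(\cdot)$ denote distance from $b_i$ in $H$. Compute a breadth-first tree from each of $b_1$ and $b_2$. Look for a vertex $w$, with parents $p$ and $q$ in the two trees respectively, such that for some finite $j$
\[
\rho_1(w)=\rho_2(w)=j,\qquad \rho_2(p)\ge j,\qquad \rho_1(q)\ge j,\qquad pq\notin E(H).
\]
Fail if there is no such vertex.

Suppose that $w$ is found. Let $p_0\cdots p_{j-1}$ be the tree path from $b_1$ to $p$, and $q_0\cdots q_{j-1}$ the tree path from $b_2$ to $q$. Then $\rho_1(p_i)=\rho_2(q_i)=i$, while $\rho_2(p_i)\ge i+1$ and $\rho_1(q_i)\ge i+1$. So the two paths are disjoint, and $p_iq_l\in E(H)$ forces $i=l$. Take the largest $i$ with $p_iq_i\in E(H)$. It exists because $p_0q_0$ is an edge, and $i\le j-2$. Return $p_i\cdots p_{j-1}\,w\,q_{j-1}\cdots q_i$, which is a hole of length $2(j-i)+1$.

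Now let $H$ be plain, and let $b_1b_2$ lie on a clean shortest odd hole $C$ of length $2j+1$. Let $w$ be the vertex of $C$ opposite to $b_1b_2$. By Lemma~\ref{lem:geo}, $\rho_1(w)=\rho_2(w)=j$. Applying the lemma twice, we may replace the two halves of $C$ by the two tree paths to $w$ and still have a clean shortest odd hole. On this hole $p$ and $q$ are nonadjacent. One more application gives $\rho_2(p)=\rho_1(q)=j$. So the procedure does not fail.
\end{proof}

\subsection{Proving Lemma~\ref{lem:sweep}}\label{sub:sweep}

Assume the hypothesis of Lemma~\ref{lem:sweep}, and let $k=\|C\|\ge7$. Write the vertices of $C$ in order as $c_i$, $i\in\mathbb Z$, with $c_{i+k}=c_i$. The interval $[a,b]$ stands for the path $c_a\cdots c_b$, and $i$ is \emph{inside} $[a,b]$ if $a<i<b$.

We call $c_i$ a \emph{pole} if $i-a$ is odd for every gap $[a,b]$ that has $i$ inside. All gaps are even by Lemma~\ref{lem:stable}, so this does not depend on the orientation of $C$. Since no edge is heavy, every edge of $C$ has both ends inside some gap.

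\begin{lemma}\label{lem:pole}
Fix an edge of $C$. Among all $S$-gaps that have both ends of this edge inside, over all nonempty stable sets $S\subseteq M$, let $[0,T]$ be a longest one. Then $c_0$ and $c_T$ are poles, and $c_t$ is not a pole for any even $t$ inside $[0,T]$.
\end{lemma}

We reduce Lemma~\ref{lem:sweep} to Lemma~\ref{lem:pole} and then prove the latter.

\begin{proof}[Proof of Lemma~\ref{lem:sweep}]
(1) By Lemma~\ref{lem:pole}, there is a pole $c$. Apply the lemma again, to an edge at $c$. Then $c=c_t$ for an odd $t$ inside $[0,T]$, where $T<k$ is even. The shorter of $[0,t]$ and $[t,T]$ is an interval $[p,q]$ of odd length less than $k/2$ whose ends are both poles.

List the inclusion-maximal gaps as $[a_j,b_j]$, $j\in\mathbb Z$, with $a_j$ and $b_j$ strictly increasing. Both $b_j-1$ and $b_j$ are inside some maximal gap, which must come later in the list. Hence $a_{j+1}\le b_j-2$.

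Let $j$ be the largest index with $a_j<q$ and $a_j\equiv q\pmod2$. It exists, because any maximal gap with $p$ inside has these two properties. This also shows that $b_j>p$. Since $c_q$ is a pole, $q$ is not inside $[a_j,b_j]$, so $b_j\le q$.

Some later maximal gap has $q$ inside, so $a_{j+1}<q$. By the choice of $j$, we have $a_{j+1}\equiv p\pmod 2$. Since $c_p$ is a pole and $b_{j+1}>p$, it follows that $a_{j+1}\ge p$.

Thus $D=[a_{j+1},b_j]$ lies in $[p,q]$ and has odd length at least three. A major vertex with no neighbor in $D$ would give a maximal gap starting before $a_{j+1}$ and ending after $b_j$, which is impossible. Major vertices having the gaps $[a_{j+1},b_{j+1}]$ and $[a_j,b_j]$ belong to $U$ and $U'$, respectively. So $D$ is a sweep.

(2) Renumber so that $D=[0,\ell]$ with $u=c_0$. As $\ell$ is odd, $x$ and $x'$ are adjacent by Lemma~\ref{lem:even}. Suppose that some $z\in M$ lies outside $N[\{x,x'\}]$. Let $c_f$ and $c_g$ be its first and last neighbors in $D$. By Lemma~\ref{lem:even}, both $f$ and $\ell-g$ are even, so $g-f$ is odd.

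If $g-f\ge3$, then $x\,c_0\cdots c_f\,z\,c_g\cdots c_\ell\,x'$ is an odd hole of length at most $\ell+2<k$. Hence $g=f+1$. Since $\ell\ge3$, we may assume by symmetry that $g\le\ell-2$.

Let $[0,b]$ be the gap of $x$ that contains $D$. Then $b$ is even and $\ell<b\le k-3$. Let $[g,h]$ be the gap of $z$ that starts at $g$. Then $h$ is odd and $h>\ell$. If $h>b$, then $z\,c_g\cdots c_b\,x$ is an odd induced path, contrary to Lemma~\ref{lem:even}. So $h\le b-1\le k-4$.

Let $i\in[\ell,h]$ be largest such that $c_i$ is adjacent to $x'$. By Lemma~\ref{lem:even} for $x'$ and $z$, the number $h-i$ is even. Since $i\ge f+3$, the cycle
\[
x\,c_0\cdots c_f\,z\,c_h\,c_{h-1}\cdots c_i\,x'
\]
is a hole. Its length $f+(h-i)+5$ is odd and at most $h+2\le k-2$, a contradiction.
\end{proof}

\subsubsection{Proving Lemma~\ref{lem:pole}}

\begin{proof}[Proof of Lemma~\ref{lem:pole}]
Let $[0,T]$ be an $S$-gap as in the statement. By Lemma~\ref{lem:stable}, $T$ is even, so $4\le T\le k-1$.

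\emph{Claim 1: Every $t$ inside $[0,T]$ is inside a gap of a member of $S$ whose ends are even integers.}

Let $t$ be the least counterexample. Since $c_t\notin\Gamma(S)$, it is inside a gap $[a',b']$ of some $y\in S$, and $a'$ is odd. As $c_0\in\Gamma(S)$, we have $0<a'<t$. So $a'$ is inside a gap $[a,b]$ of some $x\in S$ with $b$ even, and $b\le t$ by the choice of $t$. Then $y\,c_{a'}\cdots c_b\,x$ is an odd induced path, contrary to Lemma~\ref{lem:even}. This proves Claim~1, and with it the last assertion of the lemma.

\emph{Claim 2: A major vertex $z$ nonadjacent to $c_0$ is adjacent to all of $S$.}

Suppose that $z$ is nonadjacent to $y\in S$. Let $S'=(S\setminus N(z))\cup\{z\}$, which is stable and contains $y$. Since $c_0\notin\Gamma(S')$, the maximality of $T$ gives a $t$ inside $[0,T]$ with $c_t\in\Gamma(S')$.

For any such $t$, the vertex $c_t$ is nonadjacent to some $x\in S\cap N(z)$. The cycle $y\,c_0\,x\,z\,c_t$ is then a $5$-hole unless $t=1$. So $t=1$ is the only possibility. The interval $[1,T]$ has odd length at least three, so it is not an $S'$-gap. Hence $z$ is nonadjacent to $c_T$. But now $y\,c_T\,x\,z\,c_1$ is a $5$-hole. This proves Claim~2.

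Let $z$ be a major vertex nonadjacent to $c_0$, and let $t>0$ be least such that $z$ is adjacent to $c_t$. By the maximality of $T$, we have $t<T$. Suppose that $t$ is even. By Claim~1, $t$ is inside a gap $[a,b]$ of some $x\in S$ with $a\ge0$ and $b$ even. By Claim~2, $x\,c_a\cdots c_t\,z$ is a hole. Its length $t-a+3$ is odd and at most $b-a+1\le k-2$, a contradiction. So $t$ is odd, and $c_0$ is a pole. By symmetry, so is $c_T$.
\end{proof}

\section{Graphs of bounded degeneracy}\label{sec:deg}

In this section $G^*=G$. In linear time, order the vertices so that each $v$ has a set $N^+(v)$ of at most $d$ later neighbors~\cite{MB}. We have $m\le dn$. Each vertex is the first vertex of at most $d^2$ triangles, so all triangles can be listed in $O(d^2n)$ time.

\begin{lemma}\label{lem:easydeg}
In $O(d^4n^2(d+\log^2n))$ time, one can find an odd hole of $G$ or confirm that $G$ is plain.
\end{lemma}

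\begin{lemma}\label{lem:nonnbr}
Let $C$ be a shortest odd hole of a plain graph, and let $y\in M$. Then $C$ has a path $b_0b_1b_2b_3$ with $b_1,b_2\in N(y)$ such that every $w\in M\setminus N[y]$ satisfies one of the following:
\begin{itemize}
\item $w$ is adjacent to $b_1$ and $b_2$;
\item $w$ is adjacent to $b_1$ and $b_3$, and $b_3\in N(y)$;
\item $w$ is adjacent to $b_0$ and $b_2$, and $b_0\in N(y)$.
\end{itemize}
\end{lemma}

We derive Theorem~\ref{thm:deg} from these two lemmas, and then prove them in \S\ref{sub:easydeg} and \S\ref{sub:nonnbr}.

\begin{proof}[Proof of Theorem~\ref{thm:deg}]
Consider an odd antihole, and let $v$ be its first vertex. Its vertex set consists of $v$, a subset of $N^+(v)$, and the two ends of an edge of $G$. Trying all such sets takes $O(2^dd^2nm)$ time.

For odd holes, we may assume by Lemma~\ref{lem:easydeg} that $G$ is plain. Apply Lemma~\ref{lem:test} to $(G,e)$ for every edge $e$. Also apply it to every tracker $(G-(Y\cup Y'),pq)$, where $(y,p,q)$ is an ordered triangle, $Y\subseteq\{y\}\cup N^+(y)\cup N^+(p)$, and $Y'$ is one of
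\begin{gather*}
Y_0=\varnothing,\qquad Y_1=N(p)\cap N(q),\qquad Y_2=(N(p)\cup N(q))\setminus N[y],\\
Y_2\cap N(r)\quad\text{for some } r\in N^+(y).
\end{gather*}
Choices that delete $p$ or $q$ are skipped. There are $O(4^dd^3n)$ trackers, and each costs $O(dn)$ time.

Let $C$ be a shortest odd hole. If $C$ is clean, then some $(G,e)$ is lucky. Otherwise, let $y$ be the first vertex of $M$, and let $X=M\setminus N[y]$. Then $M\subseteq\{y\}\cup N^+(y)\cup X$. Take $b_0b_1b_2b_3$ from Lemma~\ref{lem:nonnbr}. We will choose an edge $pq$ of $C$ with $p,q\in N(y)$, and a set $Y'$ disjoint from $C$ with $X\subseteq Y'\cup N^+(p)$. The tracker with $Y=M\cap(\{y\}\cup N^+(y)\cup N^+(p))$ is then lucky.
\begin{itemize}
\item If $y$ is adjacent to neither $b_0$ nor $b_3$, take $(p,q)=(b_1,b_2)$ and $Y'=Y_1$.
\item If $y$ is adjacent to both, take $(p,q)=(b_1,b_2)$ and $Y'=Y_2$.
\item Otherwise, by symmetry, $y$ is adjacent to $b_3$ and not to $b_0$. Then $X\subseteq N(b_1)\cap(N(b_2)\cup N(b_3))$. If $b_1$ precedes $y$, then $X\subseteq N^+(b_1)$, and we take $(p,q)=(b_1,b_2)$ and $Y'=Y_0$. If $y$ precedes $b_1$, take $(p,q)=(b_2,b_3)$ and $Y'=Y_2\cap N(b_1)$.
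\end{itemize}
So the algorithm finds an odd hole. Task (3) follows by~\cite{CRST}.
\end{proof}

\subsection{Proving Lemma~\ref{lem:easydeg}}\label{sub:easydeg}

The following observation is immediate from the definition of a pyramid.
\begin{itemize}
\item[($*$)] Let $Z$ be a hole. Let $R$ be an induced path disjoint from $Z$, with distinct ends $r$ and $s$, whose interior has no neighbor in $Z$. Suppose that the neighbors of $r$ in $Z$ are the two ends of an edge. Suppose also that $s$ has exactly one neighbor in $Z$, and that this neighbor is nonadjacent to $r$. Then $V(Z)\cup V(R)$ induces a pyramid.
\end{itemize}

\begin{proof}[Proof of Lemma~\ref{lem:easydeg}]
\emph{$5$-holes.} The first vertex $v$ of a $5$-hole has both of its hole-neighbors $p,q$ in $N^+(v)$. For each of the $O(d^2n)$ induced paths $pvq$ of this kind, look for an edge between $N(p)\setminus N[\{v,q\}]$ and $N(q)\setminus N[\{v,p\}]$ in $O(m)$ time.

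\emph{Pyramids.} Enumerate each triangle $B=\{b_1,b_2,b_3\}$, with $b_1$ its first vertex. Also enumerate each neighbor $u\notin B$ of $b_1$ that is nonadjacent to $b_2$ and $b_3$. There are $O(d^2m)$ choices.

Obtain $G_1$ from $G$ by deleting all vertices outside $B$ with at least two neighbors in $B$, and all neighbors of $b_1$ other than $u,b_2,b_3$. For $i\in\{2,3\}$, let $S_i$ be the set of neighbors of $b_i$ in $G_1-B$. Call the components of $G_1-(B\cup S_2\cup S_3)$ \emph{pieces}, and let $F$ be the vertex set of the piece containing $u$. Let $N_i$ be the set of vertices of $S_i$ with a neighbor in $F$. Let $G_2$ be $G_1[B\cup F\cup N_2\cup N_3]$ without the edges of $B$. We test three conditions in order.
\begin{enumerate}[label=(\alph*)]
\item $G_2$ has an induced tree containing $B$.
\item For some $\{i,j\}=\{2,3\}$, the graph $G_1$ has a path from $N_i$ to $b_j$ whose interior avoids $B\cup S_i\cup N[F]$.
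\item Some nonadjacent $a\in N_2$ and $a'\in N_3$ both have neighbors in the same piece $F'$, other than the piece $F$.
\end{enumerate}
Test (a) takes $O(m\log^2n)$ time, and test (b) takes $O(m)$. For (c), examine the pairs attached to each piece until a non-edge appears. A set of $s$ vertices spans at most $ds$ edges, so this takes $O(dm)$ time over all pieces. The total is $O(d^4n^2(d+\log^2n))$.

\emph{Claim 1: If a pyramid has base $B$ and contains $u$, then (a), (b), or (c) holds.}

The pyramid lies in $G_1$ and has exactly one vertex $u_i$ in each $S_i$. If its apex is neither $u_2$ nor $u_3$, then its vertices outside $B\cup\{u_2,u_3\}$ all lie in $F$, and (a) holds.

So let the apex be $u_i$, and let $\{i,j\}=\{2,3\}$. The leg to $b_1$ has its interior in $F$, so $u_i\in N_i$. Let $Q$ be the set of vertices strictly between $u_i$ and $u_j$ on the leg to $b_j$. It is empty or lies in a single piece. If $u_j\notin N_j$, then $Q\cap F=\varnothing$, and this leg satisfies (b). If $u_j\in N_j$, then (a) holds when $Q\subseteq F$, and (c) holds otherwise.

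\emph{Claim 2: Each of (a), (b), and (c) yields a pyramid of $G$.}

For (a), let $T$ be a minimal such tree. Its leaves lie in $B$, and $b_1$ is one of them. If $T$ has three leaves, it gives a pyramid with base $B$. Otherwise $T$ is a path from $b_1$ through $b_i$ to $b_j$, where $\{i,j\}=\{2,3\}$.

Its subpath from $b_1$ to $b_i$, with the edge $b_1b_i$, is a hole $Z$ containing $u$. Let $T'$ be its subpath from $b_i$ to $b_j$. Let $s$ and $s'$ be the neighbors of $b_i$ and $b_j$ in $T'$, respectively. The only edge between $\inte(T')$ and $Z$ is $sb_i$, and $s\ne s'$.

The vertex $s'$ has a neighbor in $F$, and $F$ is connected and meets $Z$. So there is a shortest path $R$ from $s'$, continuing in $F$, to a vertex $r$ with a neighbor in $Z$. The vertex $r$ is adjacent to neither $b_1$ nor $b_i$. If its neighbors in $Z$ are not the two ends of an edge, then $V(Z)\cup V(R)\cup\{b_j\}$ contains a pyramid with base $B$. If they are, apply ($*$) to $Z$ and a shortest $rs$-path of $G[V(R)\cup\inte(T')]$.

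For (b), take a shortest such path, and let $a\in N_i$ be its first vertex. This path, the edge $ab_i$, and a shortest path from $a$ through $F$ to $b_1$ are the legs of a pyramid.

For (c), we may assume that (a) fails. Let $Q$ and $Q'$ be induced $aa'$-paths with interiors in $F$ and $F'$, respectively. Then $Z=Q\cup Q'$ is a hole. Let $R$ be a shortest path from $b_1$, continuing in $F$, to a vertex $r$ with a neighbor in $Q$; possibly $r=b_1$.

The neighbors of $r$ in $Q$ are the two ends of an edge. Otherwise $V(R)\cup V(Q)\cup B$ would contain a tree as in (a). This edge misses one of $a$ and $a'$, say $a$. Apply ($*$) to $Z$ and the path obtained by extending $R$ from $b_1$ to $b_2$. This proves Claim~2.

\emph{Jewels.} We may now assume that $G$ has no $5$-hole and no pyramid. Consider a jewel. If $v_5$ is adjacent to neither $v_2$ nor $v_3$, there is a $5$-hole. If it is adjacent to exactly one, say $v_2$, there is a pyramid with base $\{v_1,v_2,v_5\}$ and apex $v_4$. So $v_5$ is adjacent to both. By symmetry, let $v_2$ precede $v_3$. It suffices to run the jewel test of \S\ref{sub:easy} for each ordered triangle $(v_1,v_2,v_5)$ and each $v_3\in N^+(v_2)$. This takes $O(d^3nm)$ time.
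\end{proof}

\subsection{Proving Lemma~\ref{lem:nonnbr}}\label{sub:nonnbr}

As in the proof of~\cite[3.4]{CSSS}, the absence of $5$-holes lets us compare the neighborhoods of adjacent major vertices.

\begin{proof}[Proof of Lemma~\ref{lem:nonnbr}]
Choose a stable set $S$ with $y\in S\subseteq M$ and $|\Gamma(S)|$ minimum. By Lemma~\ref{lem:stable}, $C$ has a path $b_0b_1b_2b_3$ with $b_1,b_2\in\Gamma(S)$.

Let $w\in M\setminus N[y]$ be nonadjacent to at least one of $b_1$ and $b_2$. The set $S'=(S\setminus N(w))\cup\{w\}$ is stable and contains $y$, and $\Gamma(S)\not\subseteq\Gamma(S')$. By minimality, there is a vertex $p\in\Gamma(S')\setminus\Gamma(S)$. It is adjacent to $y$ and $w$, and nonadjacent to some $x\in S\cap N(w)$.

If $i\in\{1,2\}$ and $w$ is nonadjacent to $b_i$, then the only possible chord of the cycle $y\,b_i\,x\,w\,p$ is $b_ip$. So $p$ is adjacent to $b_i$. The vertex $p$ lies on $C$ and differs from $b_1$ and $b_2$, so it is adjacent to at most one of them. Hence either $w$ is adjacent to $b_1$ and $p=b_3$, or $w$ is adjacent to $b_2$ and $p=b_0$.
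\end{proof}

\section{Concluding remarks}\label{sec:end}

Our gains are largest on sparse graphs. In terms of $n$ alone, Theorem~\ref{thm:main} gives $O(n^6\log^2n)$, which is a factor of $n$ above the $\tilde O(n^5)$ cost of the pyramid test in~\cite{LLT}.

The natural target is $\tilde O(m^{5/2})$, the cost of one near-linear search per triangle in the worst case. We have not reached it. Our sweeps and our jewel test each spend a search on every pair of edges, and both would have to be improved. We also do not know whether the factor $4^d$ in Theorem~\ref{thm:deg} can be made polynomial. Finally, the hole that we return need not be shortest, so the bounds of~\cite{CLL} for shortest odd and even holes are not affected.

\end{document}
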